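\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{ass}{Assumption}
\theoremstyle{definition}
\newtheorem{alg}{Algorithm}

\def\E{\mathrm{E}}
\def\pr{\mathrm{P}}
\def\N{\mathrm{N}}
\def\T{{\mathrm{\scriptscriptstyle T}}}
\def\bbR{\mathbb R}
\def\op{\mathrm{op}}
\def\fro{\mathrm{F}}
\def\dif{\mathrm{d}}
\def\clip{\mathrm{clip}}

\title{Computational Limits of Robust Location and Scatter Estimation\\ in Contaminated Gaussian Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider $n$ observations from a $p$-dimensional Gaussian distribution with unknown mean and variance matrix, subject to Huber's $\epsilon$-contamination. Depth-based and generative adversarial estimators attain the minimax rate $\epsilon+\sqrt{p/n}$ in the $L_2$ and operator norms. We show that no polynomial-time estimator attains this rate, for either parameter, if any one of three standard average-case conjectures holds. The main tool is an exact reduction which turns an eigenspace of a spiked random matrix into data from a Gaussian mixture. If a spike in a Wigner matrix cannot be detected efficiently below the spectral threshold, then for every fixed $\epsilon>0$ and fixed $p/n\le1$ the operator-norm error is at least $(p/n)^{1/3}/3$. Under the same conjecture for Wishart matrices we determine the tractable rates for fixed $p/n$: the location error is of order $\sqrt\epsilon+\sqrt{p/n}$ for small $\epsilon$, no scatter estimator improves on a constant matrix, and affine invariant errors are unbounded. Under the tensor PCA conjecture, $p^{2-\eta}/\epsilon^2$ observations do not suffice for an error of $O(\epsilon)$. Earlier lower bounds for these problems concerned restricted classes of algorithms.
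\end{abstract}

\section{Introduction}

Consider a sample $X_1,\ldots,X_n$ of independent vectors in $\bbR^p$ with common distribution
\begin{align}
P_\epsilon=(1-\epsilon)\N(\mu^*,\Sigma^*)+\epsilon Q, \label{eq:huber}
\end{align}
as in Huber (1964). The distribution $Q$ is arbitrary, and both $\mu^*$ and $\Sigma^*$ are unknown. After rescaling, we take $0\prec\Sigma^*\preceq I$. The minimax rate for $\|\hat\mu-\mu^*\|_2$ and $\|\hat\Sigma-\Sigma^*\|_\op$ is $\epsilon+\sqrt{p/n}$ (Chen, Gao and Ren 2018). The question studied here is whether an estimator running in polynomial time can attain it.

\medskip\noindent{\bf Existing work.}\;
The minimax rate is attained by maximizing half-space depth and matrix depth (Chen, Gao and Ren 2018), and by global solutions of generative adversarial nets (GANs) with neural network discriminators (Gao, Yao and Zhu 2020). No polynomial-time algorithm is known for either. Wang and Tan (2021) made the training of the discriminator a concave problem by using splines. Their $L_2$ rate is $\epsilon\sqrt p+\sqrt{p/n}$, and they suggested that the loss may be a cost of this tractability.

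Polynomial-time methods come close to the minimax rate in two situations. If $\Sigma^*$ is known, then $\mu^*$ can be estimated with error $O(\epsilon)$ from about $p/\epsilon^2$ observations (Diakonikolas, Kane, Pensia and Pittas 2023). If about $p^2/\epsilon^2$ observations are available, then $\Sigma^*$ can be estimated with error $O(\epsilon\log(1/\epsilon))$ (Cheng et al.\ 2019). With $\Sigma^*$ unknown and $n$ proportional to $p$, the best known location error is of order $\sqrt\epsilon+\sqrt{p/n}$ (Diakonikolas, Kane and Pensia 2020).

The evidence that these gaps are necessary consists of lower bounds for restricted classes of algorithms: statistical queries (Diakonikolas, Kane and Stewart 2017; Diakonikolas, Kong and Stewart 2019), low-degree polynomials (Mao and Wein 2021; Diakonikolas, Hopkins, Pensia and Tiegel 2024), and sum-of-squares relaxations (Diakonikolas, Karmalkar, Pang and Potechin 2024). Such bounds have been circumvented by efficient algorithms in closely related problems (Zadik et al.\ 2022; Jia and Vijayaraghavan 2026).

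A reduction from an established conjecture applies to every algorithm. Reductions are known for robust estimation of a sparse mean (Brennan and Bresler 2020), and for worst-case data without a Gaussian component (Hardt and Moitra 2013; Hopkins and Li 2019). Lattice-based reductions give Gaussian mixtures that are hard at every polynomial sample size (Bruna et al.\ 2021), whereas model (\ref{eq:huber}) becomes easy once $n$ is large enough. We are not aware of an earlier reduction to model (\ref{eq:huber}) with unrestricted $\mu^*$ and $\Sigma^*$ from any of the conjectures used below.

\medskip\noindent{\bf Our work.}\;
We give three reductions, summarized in Table~\ref{tab:rates}. Each of them, under its own assumption, rules out the minimax rate for both location and scatter.

The first starts from the spiked Wigner model. It shows that a tractable estimator with the accuracy of matrix depth would detect a rank-one signal strictly below the spectral threshold. The leading eigenvectors of the Wigner matrix, after a random change of basis, are used as the data matrix. Proposition~\ref{pro:exact} shows that, given two latent variables, the rows of this matrix are \emph{exactly} independent and Gaussian, in every finite dimension. Near the threshold, a fraction $\rho$ of the eigenvectors carries a fraction of order $\rho^{1/3}$ of the signal. This exceeds the sampling error $\rho^{1/2}$.

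The second applies the same representation to the spiked Wishart model, and determines the tractable rates when $n$ is proportional to $p$. For any fixed $\epsilon>0$ and any fixed ratio $n/p$, the constant $I/2$ is an optimal polynomial-time estimator of $\Sigma^*$. The third starts from tensor PCA and reaches sample sizes nearly quadratic in $p$, for small $\epsilon$.

\begin{table}[t]
\centering\small
\caption{Existing upper bounds and new lower bounds, with $\gamma=p/n$.}\label{tab:rates}
\begin{tabular}{llll}
\hline
& $\|\hat\mu-\mu^*\|_2$ & $\|\hat\Sigma-\Sigma^*\|_\op$ & Computation\\
\hline
Depth, neural network GAN & $O(\epsilon+\sqrt\gamma)$ & $O(\epsilon+\sqrt\gamma)$ & no efficient algorithm known\\
Spline hinge GAN & $O(\epsilon\sqrt p+\sqrt\gamma)$ & & concave inner problem\\
Filtering; the constant $I/2$ & $O(\sqrt\epsilon+\sqrt\gamma)$ & $1/2$ & polynomial time\\
\hline
Theorem~\ref{thm:wigner} (Wigner) & $\ge\sqrt\epsilon\,\gamma^{1/6}/2$ & $\ge\gamma^{1/3}/3$ & any polynomial-time method\\
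Theorem~\ref{thm:wishart} (Wishart) & $\ge\sqrt{\epsilon/(1-\epsilon)}$ & $\ge1/2$ & any polynomial-time method\\
Theorem~\ref{thm:tensor} (tensor PCA) & not $O(\epsilon)$ & not $O(\epsilon)$ & any polynomial-time method\\
\hline
\end{tabular}

\smallskip
Note: $\epsilon$ and $\gamma$ are fixed in Theorems~\ref{thm:wigner}--\ref{thm:wishart}. In Theorem~\ref{thm:tensor}, $n=p^{2-\eta}/\epsilon^2$ and $\epsilon$ is a negative power of $p$.
\end{table}

\medskip\noindent{\bf Notation.}\;
The Euclidean, operator and Frobenius norms are $\|\cdot\|_2$, $\|\cdot\|_\op$ and $\|\cdot\|_\fro$. The standard Gaussian density in any dimension is $\phi$, and $H_j$ is the monic Hermite polynomial of degree $j$. A sequence of tests is \emph{consistent} if both error probabilities tend to zero. Algorithms may be randomized. As is usual for reductions between Gaussian models, they may use real arithmetic, Gaussian sampling and eigendecomposition. Estimators may depend on $\epsilon$, and $\hat\Sigma$ is taken to be symmetric.

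\section{Numerical illustration}

For a unit vector $u\in\bbR^p$ and $\Sigma^*=I-0.99\,uu^\T$, consider
\[
0.99\,\N(-0.1\,u,\Sigma^*)+0.01\,\N(9.9\,u,\Sigma^*).
\]
This distribution has mean zero and variance matrix exactly $I$. Along $u$, the contaminated points lie $100$ standard deviations from the bulk, and a depth-based method discards them because it examines every direction. However, these points add only about $98$ to a squared norm whose standard deviation is about $\sqrt{2p}$. For large $p$, neither the norms nor the first two moments reveal $u$.

Conversely, an estimate of $\Sigma^*$ with error below $0.495$, or of $\mu^*$ with error below $0.1$, yields a direction correlated with $u$. Our first two reductions produce mixtures of this kind from a matrix in which the contamination indicators are hidden as a spike.

\section{Spiked matrices and tensors}\label{sec:models}

We review the three problems from which the reductions start. Fix $\epsilon_0\in(0,1/2)$. Let $x\in\bbR^N$ have independent entries, equal to
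\[
x_+=\sqrt{(1-\epsilon_0)/\epsilon_0}\quad\text{with probability }\epsilon_0,\qquad
x_-=-\sqrt{\epsilon_0/(1-\epsilon_0)}\quad\text{otherwise}.
\]
The entries have mean $0$, variance $1$ and a positive third moment. Put $v=x/\sqrt N$.

In the \emph{spiked Wigner model} one observes $Y=W$ under the null hypothesis and $Y=\lambda vv^\T+W$ under the alternative. Here $W$ is a symmetric $N\times N$ matrix, independent of $x$, with density proportional to $\exp(-N\|W\|_\fro^2/4)$. The largest eigenvalue gives a consistent test if $\lambda>1$.

\begin{ass}\label{ass:wigner}
For all fixed $\epsilon_0\in(0,1/2)$ and $\lambda\in(0,1)$, there is no consistent polynomial-time test in the spiked Wigner model.
\end{ass}

This is the two-point case of the conjecture that the spectral threshold is the computational threshold for every fixed centered prior. See Kunisky, Wein and Bandeira (2019) and Nagda and Wein (2026) for testing, and Lelarge and Miolane (2019) and Sohn and Wein (2025) for estimation.

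In the \emph{spiked Wishart model} with a negative spike one observes $y_1,\ldots,y_J\in\bbR^N$. They are independent $\N(0,I)$ under the null hypothesis and, given $x$, independent $\N(0,I-\beta vv^\T)$ under the alternative. On the negligible event $\beta\|v\|_2^2\ge1$, the null distribution is used. The spectral threshold is $\beta^2J/N=1$.

\begin{ass}\label{ass:wishart}
For all fixed $\epsilon_0\in(0,1/2)$ and $\beta\in(0,1)$, and $J/N$ tending to a limit in $(0,1)$, there is no consistent polynomial-time test in the spiked Wishart model.
\end{ass}

This is a special case of the conjecture of Bandeira, Kunisky and Wein (2020), which is made for all sub-Gaussian priors.

In \emph{tensor PCA} of order $m$ one observes $G$ or $\lambda u^{\otimes m}+G$. Here $G$ has $p^m$ independent standard Gaussian entries, and $u$ is uniform on $\{\pm p^{-1/2}\}^p$ (Richard and Montanari 2014).

\begin{ass}\label{ass:tensor}
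For every even $m\ge4$ and every $\eta>0$, there is no consistent polynomial-time test in tensor PCA with $\lambda=p^{m/4-\eta}$.
\end{ass}

Unlike the first two assumptions, this one allows a polynomial margin from the threshold. Bresler and Harbuzova (2026) derive it from the conjectured hardness of noisy $k$-XOR. They use symmetric noise, which affects only constant factors in $\lambda$.

\section{Theory and methods}

We consider the two losses above and their affine invariant versions:
\begin{align*}
\ell_1&=\|\hat\mu-\mu^*\|_2, & \ell_2&=\|\hat\Sigma-\Sigma^*\|_\op,\\
\ell_3&=\|\Sigma^{*-1/2}(\hat\mu-\mu^*)\|_2, & \ell_4&=\|\log(\Sigma^{*-1/2}\hat\Sigma\,\Sigma^{*-1/2})\|_\op,
\end{align*}
where $\ell_4=\infty$ unless $\hat\Sigma\succ0$. Fix $\epsilon\in(0,1/2)$ and $\gamma>0$, and let $p=\lfloor\gamma n\rfloor$. We call an error $r$ \emph{tractable for $\ell_j$ with failure level $\delta$} if some polynomial-time estimator satisfies
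\begin{align}
\limsup_{n\to\infty}\ \sup_{\mu^*,\ 0\prec\Sigma^*\preceq I,\ Q}\ \pr(\ell_j>r)\le\delta. \label{eq:tractable}
\end{align}
Let $r_j(\epsilon,\gamma)$ be the infimum of the errors that are tractable with failure level $0$. Without the restriction on running time, the infimum for $j=1,2$ is of order $\epsilon+\sqrt\gamma$ when $\epsilon$ and $\gamma$ are small.

\subsection{From an eigenspace to Gaussian observations}

\begin{alg}\label{alg:eigen}
The input is a symmetric $N\times N$ matrix $S$ and an integer $1\le p<N$.
\begin{enumerate}
\item Compute $U\in\bbR^{N\times p}$, whose columns are orthonormal eigenvectors for the $p$ largest eigenvalues of $S$.
\item Independently draw a uniform $p\times p$ orthogonal matrix $O$, and a $p\times p$ Wishart matrix $T$ with identity scale and $N-1$ degrees of freedom.
\item Return the rows $X_1,\ldots,X_N$ of $X=UOT^{1/2}$.
\end{enumerate}
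\end{alg}

Let $P_0$ be a distribution of $S$ that is invariant under orthogonal conjugation, and under which the $p$th and $(p+1)$th largest eigenvalues differ almost surely. For a unit vector $e\in\bbR^N$ and $\kappa\ge0$, define $P_{\kappa,e}$ by
\begin{align}
\frac{\dif P_{\kappa,e}}{\dif P_0}(S)\propto\exp\Big(\frac\kappa2\,e^\T Se\Big), \label{eq:tilt}
\end{align}
assuming that the right side is integrable. The normalizing constant does not depend on $e$.

\begin{pro}\label{pro:exact}
Apply Algorithm~\ref{alg:eigen} to $S\sim P_{\kappa,e}$. On an extension of the probability space there are random variables $b\ge0$ and $w\in\bbR^p$, whose joint distribution does not depend on $e$, such that given $(b,w)$ the rows $X_1,\ldots,X_N$ are independent and
\[
X_i\sim\N(b\,e_i\,\Sigma_ww,\ \Sigma_w),\qquad \Sigma_w=(I+ww^\T)^{-1}.
\]
\end{pro}

\begin{rem}
The use of $N-1$ rather than $N$ degrees of freedom makes the statement exact. It places a factor $\det(X^\T X)^{-1/2}$ in the density of $X$, and this is the factor produced by a Gaussian integral over $w$.
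\end{rem}

Given $x$, both matrix models of Section~\ref{sec:models} have the form (\ref{eq:tilt}) with $e=x/\|x\|_2$:
\begin{align}
&\text{Wigner:} && S=Y, && \kappa=N\lambda\|v\|_2^2, \label{eq:S-wigner}\\
&\text{Wishart, } J=N-p: && S=-\sum_{j=1}^Jy_jy_j^\T, && \kappa=\frac{\beta\|v\|_2^2}{1-\beta\|v\|_2^2}. \label{eq:S-wishart}
\end{align}
The null hypotheses correspond to $\kappa=0$. Put
\[
u=\frac w{\|w\|_2},\qquad \alpha=\frac{\|w\|_2^2}{1+\|w\|_2^2},\qquad \nu=\frac{b\sqrt{\alpha(1-\alpha)}}{\|x\|_2}.
\]
Proposition~\ref{pro:exact} then says that, given $(x,b,w)$, the rows are independent with
\begin{align}
X_i\sim\N(x_i\nu u,\ I-\alpha uu^\T). \label{eq:rows}
\end{align}
The rows with $x_i=x_+$ are the contaminated observations. The next result gives the sizes of $\alpha$ and $\nu$.

\begin{pro}\label{pro:limit}
Let $p/N\to\rho\in(0,1)$. Under the alternative, $\alpha\to t$ and $\nu^2\to t-\rho$ in probability. In the Wigner model with $\lambda\in(0,1)$,
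\begin{align}
t=\frac2\pi\int_0^\vartheta\frac{\sin^2z}{1-2\lambda\cos z+\lambda^2}\,\dif z,
\quad\text{where $\vartheta$ is defined by }\ \rho=\frac2\pi\int_0^\vartheta\sin^2z\,\dif z. \label{eq:t-wigner}
\end{align}
In the Wishart model with $\beta\in(0,1)$,
\begin{align}
t=\frac\rho{1-\beta(1-\rho)}. \label{eq:t-wishart}
\end{align}
\end{pro}

\subsection{Lower bounds from the Wigner model}

\begin{thm}\label{thm:wigner}
Suppose that Assumption~\ref{ass:wigner} holds. Then for every $\epsilon\in(0,1/2)$ and $\gamma\in(0,1]$,
\[
r_1(\epsilon,\gamma)\ge\tfrac12\sqrt\epsilon\,\gamma^{1/6},\qquad r_2(\epsilon,\gamma)\ge\tfrac13\gamma^{1/3}.
\]
\end{thm}

At $n=p/\epsilon^2$ the minimax error is of order $\epsilon$, while Theorem~\ref{thm:wigner} gives lower bounds of order $\epsilon^{5/6}$ for location and $\epsilon^{2/3}$ for scatter. The scatter bound does not depend on $\epsilon$. For small $\gamma$ the tractable error is therefore discontinuous at $\epsilon=0$, where the sample variance matrix has error of order $\sqrt\gamma$. The hard distributions are mixtures of two Gaussians with a common variance matrix, which is within $O(\gamma^{1/3})$ of the identity.

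\begin{rem}\label{rem:constant}
The reduction also applies to estimators that succeed only with constant probability. An estimator which beats either bound with failure level $\delta<1/\sqrt2$ yields a vector whose absolute correlation with $x$ is bounded away from zero, with probability bounded away from zero (Proposition~\ref{pro:test}). The estimation form of the conjecture (Lelarge and Miolane 2019, Conjecture 10) excludes this for $\lambda<1$. Under that form, Theorem~\ref{thm:wigner} holds for every failure level below $1/\sqrt2$. By Markov's inequality, it then also bounds the upper limit of the maximum expected loss, up to a factor $\sqrt2$.
\end{rem}

\subsection{Sharp rates from the Wishart model}

\begin{thm}\label{thm:wishart}
Suppose that Assumption~\ref{ass:wishart} holds. Then for every $\epsilon\in(0,1/2)$ and $\gamma>0$,
\[
r_1(\epsilon,\gamma)\ge\sqrt{\frac\epsilon{1-\epsilon}},\qquad r_2(\epsilon,\gamma)=\frac12,\qquad r_3(\epsilon,\gamma)=r_4(\epsilon,\gamma)=\infty.
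\]
\end{thm}

The location bound has the right order. For $\epsilon$ below an absolute constant and any distribution with variance matrix at most $I$, Diakonikolas, Kane and Pensia (2020) give a polynomial-time estimator of the mean with error $O(\sqrt\epsilon+\sqrt{p/n}+\sqrt{\log(1/\delta)/n})$ and failure probability $\delta$. Together with the classical lower bound of order $\sqrt\gamma$, this gives
\[
r_1(\epsilon,\gamma)\asymp\sqrt\epsilon+\sqrt\gamma.
\]
Thus, for tractable methods with $n=O(p)$, Gaussianity gives no better rate than a bound on the variance.

The statement about $\ell_3$ and $\ell_4$ is a computational form of breakdown. With $0.1\%$ contamination and $n=10^6p$, say, no polynomial-time method estimates $\Sigma^*$ or the precision matrix to within any constant factor as $p\to\infty$.

\begin{rem}
In the Wishart model, Step 1 of Algorithm~\ref{alg:eigen} takes the orthogonal complement of the observations. This step is due to Bandeira, Kunisky and Wein (2020), who used it for certification problems. The connection between planted vectors in subspaces and Gaussian data with unknown variance is also known (Mao and Wein 2021; Davis, D\'iaz and Wang 2021; Diakonikolas, Hopkins, Pensia and Tiegel 2024). Proposition~\ref{pro:exact} adds an exact description of the output which holds for every model of the form (\ref{eq:tilt}). This is what allows the Wigner model to be used.
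\end{rem}

\subsection{Nearly quadratic sample sizes from tensor PCA}

\begin{thm}\label{thm:tensor}
Suppose that Assumption~\ref{ass:tensor} holds. For every $K\ge1$ there is $a_0=O(K^2)$ with the following property. Fix $a\ge a_0$ and $\eta\in(0,1)$, and let
\[
\epsilon=p^{-a},\qquad n=\lceil p^{2-\eta}/\epsilon^2\rceil.
\]
Then for $j=1,2$, every polynomial-time estimator satisfies
\[
\limsup_{p\to\infty}\ \sup_{\mu^*,\ I/2\preceq\Sigma^*\preceq I,\ Q}\ \pr(\ell_j>K\epsilon)>0.
\]
\end{thm}

Here $n$ exceeds the sample size $p/\epsilon^2$ needed by depth-based estimators by the factor $p^{1-\eta}$. Since $K$ is arbitrary, no tractable method has error $O(\epsilon)$ at this sample size, uniformly in $(p,\epsilon)$. The exponent $2$ is the one at which known algorithms reach the error $O(\epsilon\log(1/\epsilon))$.

\section{Discussion}

\subsection{Comparison with adversarial and depth-based estimators}

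The error bounds of Gao, Yao and Zhu (2020) concern global solutions of a minimax program. Under any one of Assumptions~\ref{ass:wigner}--\ref{ass:tensor}, no polynomial-time training procedure finds solutions with the same guarantee for all $Q$, whatever the objective function or the discriminator class. The same applies to approximate maximization of depth. Under Assumption~\ref{ass:wigner} or~\ref{ass:wishart}, the failure already occurs for mixtures of two Gaussians.

For the spline GANs of Wang and Tan (2021), our results confirm that tractability has a statistical cost in the $L_2$ norm. When $n$ is proportional to $p$, Theorem~\ref{thm:wishart} identifies the necessary cost as the replacement of $\epsilon$ by $\sqrt\epsilon$, which is less than the factor $\sqrt p$ in their bound. Our hard variance matrices differ from the identity in one direction only. They give no obstruction in the maximum norm or in the $p^{-1/2}$-Frobenius norm.

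\subsection{Limitations}

The reductions are unconditional, but the lower bounds rest on unproved conjectures. Bounds for restricted algorithms predict that, for fixed $\epsilon$, a constant operator-norm error is unavoidable up to $n=p^{2-\eta}$. We do not prove this. Theorem~\ref{thm:wishart} gives a constant error only for $n=O(p)$. Theorem~\ref{thm:tensor} reaches the exponent $2$, but only for very small $\epsilon$, and its gap is an arbitrarily large constant rather than a power of $\epsilon$. We also do not know whether Assumption~\ref{ass:wigner} alone implies the conclusion of Theorem~\ref{thm:wishart}.

\section{Main proofs}

\subsection{Proof of Proposition~\ref{pro:exact}}

Let $V$ be the column space of $U$, which is also that of $X$, and let $\Pi$ be the orthogonal projection onto $V$. Define
\[
t_N=\|\Pi e\|_2^2,\qquad A=\frac{(\Pi e)^\T S(\Pi e)}{t_N},\qquad B=\frac{(e-\Pi e)^\T S(e-\Pi e)}{1-t_N}.
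\]
Almost surely $0<t_N<1$. Because $V$ is the leading eigenspace, $A>B$ and
\begin{align}
e^\T Se=t_NA+(1-t_N)B=A-(A-B)(1-t_N). \label{eq:split}
\end{align}
Set $b=\sqrt{\kappa(A-B)}$.

\medskip
(Step 1) We show that under $P_0$ the pair $(A,B)$ is independent of $X$, with a distribution $F$ that does not depend on $e$. By invariance, we may write
\[
S=H\begin{pmatrix}O_1\Lambda_1O_1^\T&0\\0&O_2\Lambda_2O_2^\T\end{pmatrix}H^\T.
\]
Here $\Lambda_1$ and $\Lambda_2$ are diagonal and contain the $p$ largest and the remaining eigenvalues. The matrices $H,O_1,O_2$ are uniform orthogonal matrices, independent of each other and of the eigenvalues. The space $V$ is spanned by the first $p$ columns of $H$. Given $H$, we have $A=\xi_1^\T\Lambda_1\xi_1$ and $B=\xi_2^\T\Lambda_2\xi_2$, where $\xi_1,\xi_2$ are independent uniform unit vectors, independent of the eigenvalues. This conditional distribution depends on neither $H$ nor $e$. Given $S$, the matrix $UO$ is a uniform orthonormal basis of $V$, so the conditional distribution of $X$ depends on $S$ only through $V$. The claim follows.

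\medskip
(Step 2) We find the density of $X$ under $P_0$. The matrix $UO$ is uniform among $N\times p$ matrices with orthonormal columns, and is independent of $T=X^\T X$. If $T$ had $N$ degrees of freedom, this would be the polar decomposition of a standard Gaussian matrix. The ratio of the Wishart densities with $N-1$ and $N$ degrees of freedom is proportional to $\det(T)^{-1/2}$. Hence $X$ has Lebesgue density proportional to
\[
\det(X^\T X)^{-1/2}\exp(-\|X\|_\fro^2/2).
\]

(Step 3) By (\ref{eq:split}), the likelihood ratio (\ref{eq:tilt}) is a function of $(A,B,X)$. Under $P_{\kappa,e}$, the distribution of $(A,B,X)$ is therefore proportional to
\begin{align}
\exp(\kappa A/2)\,F(\dif A,\dif B)\ \det(X^\T X)^{-1/2}\exp\Big\{-\frac{\|X\|_\fro^2+b^2(1-t_N)}2\Big\}\,\dif X. \label{eq:joint1}
\end{align}
Let $\hat w=b(X^\T X)^{-1}X^\T e$ be the least squares coefficient of $be$ on $X$. With an independent $\zeta\sim\N(0,I_p)$, define
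\begin{align}
w=\hat w+(X^\T X)^{-1/2}\zeta. \label{eq:w}
\end{align}
The conditional density of $w$ is $(2\pi)^{-p/2}\det(X^\T X)^{1/2}\exp\{-\|X(w-\hat w)\|_2^2/2\}$, and
\[
\|X(w-\hat w)\|_2^2+b^2(1-t_N)=\|Xw-be\|_2^2.
\]
When (\ref{eq:joint1}) is multiplied by this density, the determinants cancel. The distribution of $(A,B,w,X)$ is thus proportional to
\[
\exp(\kappa A/2)\,F(\dif A,\dif B)\,\dif w\ \prod_{i=1}^N\exp\Big\{-\frac{\|X_i\|_2^2+(w^\T X_i-be_i)^2}2\Big\}\,\dif X_i.
\]
Completing the square shows that the $i$th factor is the density of $\N(be_i\Sigma_ww,\Sigma_w)$ multiplied by
\[
(2\pi)^{p/2}(1+\|w\|_2^2)^{-1/2}\exp\Big\{-\frac{b^2e_i^2}{2(1+\|w\|_2^2)}\Big\}.
\]
This gives the conditional distribution of the rows. The product of the multipliers involves $e$ only through $\sum_ie_i^2=1$, so the distribution of $(b,w)$ does not depend on $e$. \qed

\subsection{Proof of Proposition~\ref{pro:limit}}

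We keep the preceding notation, and all limits are in probability. Steps 1 and 2 show that in both models
\begin{align}
t_N\to t,\qquad \frac{b^2}N\to\frac{t-\rho}{t(1-t)}. \label{eq:tb}
\end{align}

(Step 1) Consider the Wigner model, and write $Y=\lambda_Nee^\T+W$ with $\lambda_N=\lambda\|v\|_2^2\to\lambda$. Let $\sigma$ be the semicircle distribution on $[-2,2]$, and $s(z)=\int(y-z)^{-1}\sigma(\dif y)$. For nonreal $z$, the semicircle law and orthogonal invariance give $e^\T(W-zI)^{-1}e\to s(z)$. By the Sherman--Morrison formula,
\[
e^\T(Y-zI)^{-1}e\to\frac{s(z)}{1+\lambda s(z)}.
\]
The limit is bounded, because $|s|\le1$ and $\lambda<1$. At $y\in[-2,2]$, the boundary value of $s$ has modulus $1$ and real part $-y/2$. By Stieltjes inversion, the spectral measure of $Y$ with respect to $e$ converges weakly to
\begin{align}
\sigma_\lambda(\dif y)=\frac{\sigma(\dif y)}{1+\lambda^2-\lambda y}. \label{eq:spectral}
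\end{align}
By interlacing, the $p$th largest eigenvalue of $Y$ tends to the upper $\rho$-quantile of $\sigma$, which is $2\cos\vartheta$. Also, $\|Y\|_\op\le4$ with probability tending to one. Hence $t_N\to\sigma_\lambda([2\cos\vartheta,2])$, which is (\ref{eq:t-wigner}). For the same reasons, $A$ and $B$ tend to the conditional means of $\sigma_\lambda$ on $[2\cos\vartheta,2]$ and $[-2,2\cos\vartheta]$. Integrating $1+\lambda^2-\lambda y$ against (\ref{eq:spectral}) over these two intervals gives
\[
\lambda A\to1+\lambda^2-\frac\rho t,\qquad \lambda B\to1+\lambda^2-\frac{1-\rho}{1-t}.
\]
Since $b^2/N=\lambda_N(A-B)$, we obtain (\ref{eq:tb}).

\medskip
(Step 2) Consider the Wishart model, with $\beta_N=\beta\|v\|_2^2\to\beta$. Now $V$ is the orthogonal complement of $y_1,\ldots,y_J$. Thus $V=(I-\beta_Nee^\T)^{-1/2}V_0$ for a uniform $p$-dimensional subspace $V_0$. The squared norm $t_N^0$ of the projection of $e$ onto $V_0$ tends to $\rho$. Moreover,
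\[
\frac{t_N}{1-t_N}=\max_{z\in V\setminus\{0\}}\frac{(e^\T z)^2}{\|z-ee^\T z\|_2^2}=\frac1{1-\beta_N}\cdot\frac{t_N^0}{1-t_N^0}.
\]
This gives $t_N\to t$ with $t$ as in (\ref{eq:t-wishart}). Next, $A=0$, and (\ref{eq:split}) gives
\[
-\frac{(1-t_N)B}N=\frac1N\sum_{j=1}^J(e^\T y_j)^2\to(1-\rho)(1-\beta).
\]
Hence $b^2/N\to\beta(1-\rho)/(1-t)$. By (\ref{eq:t-wishart}), $\beta(1-\rho)=(t-\rho)/t$, and (\ref{eq:tb}) follows.

\medskip
(Step 3) By (\ref{eq:w}), $w=T^{-1/2}z$, where $z=bO^\T U^\T e+\zeta$ is independent of $T$. For such a vector, $\|z\|_2^2/(z^\T T^{-1}z)$ has the $\chi^2_{N-p}$ distribution (Muirhead 1982, Theorem 3.2.12). Since $\|U^\T e\|_2^2=t_N$, (\ref{eq:tb}) gives $\|z\|_2^2/N\to(t-\rho)/(1-t)+\rho$. Therefore
\[
\|w\|_2^2\to\frac1{1-\rho}\Big(\frac{t-\rho}{1-t}+\rho\Big)=\frac t{1-t}.
\]
Thus $\alpha\to t$ and $\nu^2=b^2\alpha(1-\alpha)/\|x\|_2^2\to t-\rho$. \qed

\subsection{Proofs of Theorems~\ref{thm:wigner} and~\ref{thm:wishart}}

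Both theorems follow from the next result, which uses no hardness assumption.

\begin{pro}\label{pro:test}
Fix $0<\epsilon_0<\epsilon<1/2$, $\gamma>0$, and an integer $L\ge2$ with $\rho=\gamma/L<1$. Let $n=\lfloor N/L\rfloor$ and $p=\lfloor\gamma n\rfloor$. Consider model (\ref{eq:S-wigner}) or (\ref{eq:S-wishart}) with $t>\rho$, and put $d^2=(t-\rho)\epsilon_0/(1-\epsilon_0)$. Suppose that an error $r$ is tractable for $\ell_j$ with failure level $\delta$, where
\begin{align}
\begin{array}{llll}
r<d & \text{if } j=1,\qquad & 2r<t & \text{if } j=2,\\[2pt]
r\sqrt{1-t}<d & \text{if } j=3,\qquad & \exp(2r)(1-t)<1 & \text{if } j=4.
\end{array} \label{eq:cond}
\end{align}
Then there is a polynomial-time test whose size tends to zero and whose power is at least $1-\sqrt2\,\delta-o(1)$. Moreover, under the alternative one can compute in polynomial time a vector whose absolute correlation with $x$ exceeds a positive constant, with probability at least $1-\sqrt2\,\delta-o(1)$.
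\end{pro}

\begin{proof}
Apply Algorithm~\ref{alg:eigen}, and run the estimator on $X_1,\ldots,X_n$. For $j=1,3$, let $\hat u=\hat\mu/\|\hat\mu\|_2$, or any unit vector if $\hat\mu=0$. For $j=2,4$, let $\hat u$ be a unit eigenvector for the smallest eigenvalue of $\hat\Sigma$. The test rejects if $|M|>N^{-1/4}$, where
\[
M=\frac1{N-n}\sum_{i>n}(\hat u^\T X_i)^3.
\]

(Step 1) Under the null hypothesis, $b=0$. Given $w$ and $\hat u$, the variables $\hat u^\T X_i$ for $i>n$ are independent centered Gaussians with variance at most $1$. Hence $M=O_p(N^{-1/2})$, and the size tends to zero.

\medskip
(Step 2) Under the alternative, we compare $X_1,\ldots,X_n$ with a sample from (\ref{eq:huber}). Let $k$ be the number of entries of $x$ equal to $x_+$, and $\hat\epsilon=k/N$. With probability tending to one, $\hat\epsilon\in[\epsilon_0/2,\epsilon]$, and we work on this event.

Both $\|x\|_2$ and $\kappa$ are functions of $k$. By Proposition~\ref{pro:exact}, the distribution of $(b,w)$ given $x$ depends only on $k$. Consequently, given $(k,b,w)$, the parameters $(\alpha,\nu,u)$ are fixed and the positions of the entries $x_+$ form a uniform $k$-subset. The probability that $(x_1,\ldots,x_n)$ equals a specified vector with $l$ entries $x_+$ is then
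\[
\hat\epsilon^{\,l}(1-\hat\epsilon)^{n-l}\ \frac{\pr\{\mathrm{Bin}(N-n,\hat\epsilon)=k-l\}}{\pr\{\mathrm{Bin}(N,\hat\epsilon)=k\}}.
\]
By the local limit theorem for the binomial distribution, the fraction is at most $\sqrt{N/(N-n)}+o(1)\le\sqrt2+o(1)$, uniformly in $l$ and $\hat\epsilon$. By (\ref{eq:rows}), the conditional distribution of $(X_1,\ldots,X_n)$ is therefore at most $\sqrt2+o(1)$ times the $n$-fold product of
\[
(1-\hat\epsilon)\N(\mu^*,\Sigma^*)+\hat\epsilon\,\N(x_+\nu u,\Sigma^*),\qquad \mu^*=x_-\nu u,\quad\Sigma^*=I-\alpha uu^\T.
\]
This mixture has the form (\ref{eq:huber}), because $\hat\epsilon\le\epsilon$. The guarantee (\ref{eq:tractable}) is uniform over the parameters, so $\ell_j\le r$ with probability at least $1-\sqrt2\,\delta-o(1)$.

\medskip
(Step 3) We show that $\ell_j\le r$ forces $\hat u$ to be correlated with $u$. By Proposition~\ref{pro:limit}, $\|\mu^*\|_2\to d$ and $\alpha\to t$.
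\begin{itemize}
\item For $j=1$, the distance from $\mu^*$ to the line spanned by $\hat u$ is at most $r$. Hence $(\hat u^\T u)^2\ge1-r^2/\|\mu^*\|_2^2$.
\item For $j=2$, $\hat u^\T\Sigma^*\hat u\le\hat u^\T\hat\Sigma\hat u+r\le u^\T\hat\Sigma u+r\le1-\alpha+2r$. Hence $\alpha(\hat u^\T u)^2\ge\alpha-2r$.
\item For $j=3$, $|u^\T\hat\mu|\ge\|\mu^*\|_2-r\sqrt{1-\alpha}$ and $\|\hat\mu\|_2\le\|\mu^*\|_2+r$.
\item For $j=4$, the argument for $j=2$ gives $\hat u^\T\Sigma^*\hat u\le\exp(2r)(1-\alpha)$. Hence $\alpha(\hat u^\T u)^2\ge1-\exp(2r)(1-\alpha)$.
\end{itemize}
Put $\hat\nu=\nu\,\hat u^\T u$. By (\ref{eq:cond}) and $\nu^2\to t-\rho>0$, there is a constant $c>0$ such that $|\hat\nu|\ge c$ with probability at least $1-\sqrt2\,\delta-o(1)$.

\medskip
(Step 4) Given $(x,b,w,\hat u)$, the variables $\hat u^\T X_i$ for $i>n$ are independent Gaussians with means $\hat\nu x_i$ and a common variance at most $1$. The entries of $x$ are bounded and $\hat\nu=O_p(1)$. Chebyshev's inequality and the law of large numbers for $x$ give
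\[
M=\hat\nu^3\,\E x_1^3+o_p(1).
\]
Since $\E x_1^3>0$, the bound on the power follows. In the same way, the averages over $i>n$ of $x_i\,\hat u^\T X_i$ and of $(\hat u^\T X_i)^2$ are $\hat\nu+o_p(1)$ and at most $2+o_p(1)$, respectively. The vector with entries $\hat u^\T X_i$ for $i>n$, and zero elsewhere, therefore has the asserted correlation with $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wigner}]
Take $L=2$, so that $\rho=\gamma/2\le1/2$ and $\vartheta\le\pi/2$. The integrand in the formula for $t$ in (\ref{eq:t-wigner}) is at most $1$, and tends to $(1+\cos z)/2$ as $\lambda\uparrow1$. Hence $t\to t_1=(\vartheta+\sin\vartheta)/\pi$. Also,
\[
\rho=\frac{\vartheta-\sin\vartheta\cos\vartheta}\pi\le\frac{2\vartheta^3}{3\pi},
\]
so that $\vartheta\ge(3\pi\gamma/4)^{1/3}>1.33\,\gamma^{1/3}$. Using $\sin\vartheta\ge2\vartheta/\pi$, we obtain
\[
t_1\ge\frac{(1+2/\pi)\vartheta}\pi>\frac23\gamma^{1/3},\qquad
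t_1-\rho=\frac{\sin\vartheta\,(1+\cos\vartheta)}\pi\ge\frac{2\vartheta}{\pi^2}>\frac14\gamma^{1/3}.
\]
Choose $\lambda<1$ close to $1$ and $\epsilon_0<\epsilon$ close to $\epsilon$. Then (\ref{eq:cond}) holds for every $r$ up to the bounds in the theorem. If such an $r$ were tractable with failure level $0$, Proposition~\ref{pro:test} would give a consistent test, contrary to Assumption~\ref{ass:wigner}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wishart}]
The estimator $\hat\Sigma=I/2$ shows that $r_2\le1/2$. For the lower bounds, take $r<\sqrt{\epsilon/(1-\epsilon)}$ if $j=1$, $r<1/2$ if $j=2$, and any finite $r$ if $j=3,4$. Choose $\epsilon_0$ close to $\epsilon$ and $L$ large. By (\ref{eq:t-wishart}), $t\to1$ as $\beta\uparrow1$, and then $d^2\to(1-\gamma/L)\epsilon_0/(1-\epsilon_0)$. Hence (\ref{eq:cond}) holds for some fixed $\beta<1$. By Proposition~\ref{pro:test} and Assumption~\ref{ass:wishart}, $r$ is not tractable with failure level $0$.
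\end{proof}

\subsection{Proof of Theorem~\ref{thm:tensor}}

The proof uses two lemmas, which are proved in Section~\ref{sec:details}. The first gives a contaminated Gaussian distribution that matches three moments of $\N(0,1)$. Moment matching of this kind goes back to Diakonikolas, Kane and Stewart (2017). Here the density ratio must in addition be a polynomial.

\begin{lem}\label{lem:poly}
Let $k\ge3$ be odd and $m=9k^2+1$. There is a polynomial $h=\sum_{j=4}^mc_jH_j/\sqrt{j!}$ such that, for all sufficiently small $\epsilon>0$, the function $\phi(z)\{1+\epsilon h(z)/2\}$ is the density of a distribution $(1-\epsilon)\N(\mu_\epsilon,\sigma_\epsilon^2)+\epsilon Q$ with
\[
|\mu_\epsilon|>2k\epsilon/5,\qquad 2k\epsilon/5<1-\sigma_\epsilon^2\le1/2.
\]
\end{lem}

The second lemma converts one Gaussian observation of a parameter into $n$ independent observations, losing only a factor $2$ in information. It is a constructive version of Le Cam's approximation of a local experiment by a Gaussian shift. Let $\psi:\bbR^p\to\bbR^D$ satisfy, under the standard Gaussian distribution,
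\begin{align}
\E\psi=0,\qquad\E\psi\psi^\T=I,\qquad\E\|\psi\|_2^8\le R^8. \label{eq:features}
\end{align}
Let $\clip(y)$ be the projection of $y$ onto $[-1/2,1/2]$, and let $n_i=2n-i$.

\begin{alg}\label{alg:bridge}
The input is $Z_0\in\bbR^D$. For $i=1,\ldots,n$:
\begin{enumerate}
\item Draw independent $X',X''\sim\N(0,I_p)$. Set $X_i=X'$ with probability
$\frac12+\frac12\clip[Z_{i-1}^\T\{\psi(X')-\psi(X'')\}]$, and $X_i=X''$ otherwise.
\item Set $Z_i=\{n_{i-1}Z_{i-1}-\psi(X_i)\}/n_i$.
\end{enumerate}
Return $X_1,\ldots,X_n$.
\end{alg}

\begin{lem}\label{lem:bridge}
Suppose that (\ref{eq:features}) holds, $n\ge R^4$, $\|\theta\|_2\le R/\sqrt n$, and $1+\theta^\T\psi\ge0$. Let $P_\theta$ have density $\phi\,(1+\theta^\T\psi)$. If $Z_0\sim\N(\theta,I/(2n))$, then the output of Algorithm~\ref{alg:bridge} is within total variation distance $CR^3n^{-1/4}$ of $P_\theta^{\otimes n}$, where $C$ is an absolute constant.
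\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:tensor}]
Let $k$ be the smallest odd integer with $k\ge5K$. Take $m$ and $h$ from Lemma~\ref{lem:poly}, and put $a_0=3m$. Suppose that a polynomial-time estimator has error at most $K\epsilon$ with probability tending to one, uniformly over the class in the theorem. We construct a consistent test for tensor PCA of order $m$ with $\lambda=p^{m/4-\eta/4}$. Because $m$ is even, we may assume that $u_1=p^{-1/2}$.

\medskip
(Step 1) We define the target distribution. Let $\psi_j(z)$ be the normalized Hermite tensor of order $j$, that is, the symmetric tensor with $\langle\psi_j(z),\xi^{\otimes j}\rangle=H_j(\xi^\T z)/\sqrt{j!}$ for all unit vectors $\xi$. Let $\psi=(\psi_4,\ldots,\psi_m)$, written in orthonormal bases of the spaces of symmetric tensors. Its coordinates are centered orthonormal polynomials, and $D\le mp^m$. By Gaussian hypercontractivity, (\ref{eq:features}) holds with $R=C_mp^{m/2}$ for a constant $C_m$. Put
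\[
\theta=(\epsilon c_ju^{\otimes j}/2)_{j=4}^m.
\]
Then $P_\theta$ has density $\phi(z)\{1+\epsilon h(u^\T z)/2\}$. By Lemma~\ref{lem:poly}, for large $p$ it has the form (\ref{eq:huber}) with $\mu^*=\mu_\epsilon u$ and $\Sigma^*=I-(1-\sigma_\epsilon^2)uu^\T$, and
\begin{align}
\|\mu^*\|_2>2K\epsilon,\qquad\|\Sigma^*-I\|_\op>2K\epsilon. \label{eq:sep}
\end{align}

(Step 2) We produce $Z_0$ by Gaussian cloning and partial traces, both standard devices (Brennan, Bresler and Huleihel 2018; Hopkins et al.\ 2016). Adjoin $m-1$ independent noise tensors to the input, and combine the $m$ tensors by an orthogonal matrix whose first column is constant. This gives $m$ tensors with independent noises and signal $\lambda/\sqrt m$.

Taking the trace over two indices and dividing by $\sqrt p$ lowers the order by two. Fixing one index at $1$ lowers the order by one. Each operation keeps the noise standard Gaussian and multiplies the signal by $p^{-1/2}$. For each $j=4,\ldots,m$, we reduce a separate copy to order $j$, using the second operation at most once, and then project onto the symmetric tensors. The result is $\lambda_ju^{\otimes j}+G_j$, with independent standard Gaussian $G_j$ and known
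\[
\lambda_j=m^{-1/2}p^{\lfloor j/2\rfloor/2-\eta/4}\ge m^{-1/2}p^{1-\eta/4}.
\]
Because $\epsilon\sqrt n=O(p^{1-\eta/2})$, the number $s_j=\sqrt{2n}\,\epsilon c_j/(2\lambda_j)$ lies in $[-1,1]$ for large $p$. Multiply the $j$th tensor by $s_j$, add independent Gaussian noise of variance $1-s_j^2$, and divide by $\sqrt{2n}$. The concatenation $Z_0$ is $\N(\theta,I/(2n))$ under the alternative, given $u$. Under the null hypothesis it is $\N(0,I/(2n))$.

\medskip
(Step 3) Apply Algorithm~\ref{alg:bridge}, which takes time polynomial in $p$. We have $n\ge p^{6m+1}$ and $\sqrt n\|\theta\|_2=O(p)$, so Lemma~\ref{lem:bridge} applies and $R^3n^{-1/4}\to0$. The output is thus within $o(1)$ of $P_\theta^{\otimes n}$ under the alternative, and of $\N(0,I)^{\otimes n}$ under the null hypothesis. Run the estimator, and reject if $\|\hat\mu\|_2>K\epsilon$ for the loss $\ell_1$, or if $\|\hat\Sigma-I\|_\op>K\epsilon$ for the loss $\ell_2$. By (\ref{eq:sep}), this test is consistent, contrary to Assumption~\ref{ass:tensor}.
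\end{proof}

\section{Technical details}\label{sec:details}

\subsection{Proof of Lemma~\ref{lem:poly}}

For odd $k$, define the nonnegative polynomials
\[
q_k^\pm(z)=\frac{z^{k^2-1}(z\pm k)^2}{2\,(k^2)!!}.
\]
The Gaussian moments $\int z^{2l}\phi(z)\,\dif z=(2l-1)!!$ show that $q_k^\pm\phi$ is a density with first three moments $\pm k$, $k^2+1$ and $\pm k(k^2+2)$. Under it, $H_1,H_2,H_3$ therefore have means $\pm k$, $k^2$ and $\pm k(k^2-1)$.

Let $q=(1-\omega)q_k^++\omega q_{3k}^-$, where $\omega/(1-\omega)=(k^2-1)/(27k^2-3)$. Then $\omega\le1/28$, and $H_3$ has mean zero under $q\phi$. The Hermite expansion of $q$ is thus
\[
q=1+f+h,\qquad f(z)=a_1z+\frac{a_2}2(z^2-1),\qquad a_1=(1-4\omega)k\ge\frac{6k}7,\qquad a_2\ge k^2,
\]
where $h$ is a combination of $H_4,\ldots,H_m$. Both $f$ and $h$ have even degree and a positive leading coefficient. Hence there is $C_0>0$ with $f\ge-C_0$ and $h\ge-C_0$.

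Let $\bar h=\min(h,C_0)$. Then $|\bar h|\le C_0$, and $q\ge0$ together with $f\ge-C_0$ gives $-f\le1+\bar h$. Put $s=\epsilon/2$, and suppose that $s(C_0+1)^2\le1$. Using $\exp(y)\le1+y+y^2$ for $|y|\le1$, we obtain
\[
\exp(-2s-sf)\le\exp\{s(\bar h-1)\}\le1+s\bar h-s+s^2(C_0+1)^2\le1+sh.
\]
The function $\phi\exp(-sf)$ is a multiple of the density of $\N(\mu_\epsilon,\sigma_\epsilon^2)$, with
\[
\sigma_\epsilon^2=\frac1{1+sa_2},\qquad\mu_\epsilon=-sa_1\sigma_\epsilon^2.
\]
The multiple is at least $1$ by Jensen's inequality, because $\int f\phi=0$. Hence $\phi\,(1+sh)$, which integrates to one, is at least $\exp(-\epsilon)\ge1-\epsilon$ times this Gaussian density. Finally, as $\epsilon\to0$,
\[
|\mu_\epsilon|/\epsilon\to a_1/2\ge3k/7,\qquad(1-\sigma_\epsilon^2)/\epsilon\to a_2/2\ge k^2/2,
\]
and both limits exceed $2k/5$. \qed

\subsection{Proof of Lemma~\ref{lem:bridge}}

All implied constants are absolute. Note that $1\le D\le R^2$, and write $\psi_i=\psi(X_i)$.

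\medskip
(Step 1) We analyze one draw. Because $\clip$ is odd, the density of $X_i$ given the past is $\phi(\cdot)\{1+g(Z_{i-1},\cdot)\}$, where
\[
g(z,\xi)=\E\,\clip[z^\T\{\psi(\xi)-\psi(X'')\}]\in[-1/2,1/2].
\]
Let $y=z^\T\psi(\xi)$ and $\Delta=\|z\|_2\{\|\psi(\xi)\|_2+R\}$. The argument of $\clip$ has mean $y$ and $L_3$ norm at most $\Delta$. Hence $|g|\le\Delta$ and $|y|\le\Delta$. From $|\clip(s)-s|\le\min(2s^2,4|s|^3)$ we also have $|g-y|\le\min(2\Delta^2,4\Delta^3)$. Therefore
\begin{align}
\log(1+g)\ge g-g^2/2-|g|^3\ge y-y^2/2-7\Delta^3. \label{eq:log}
\end{align}

(Step 2) We compare two distributions of $(X_1,\ldots,X_n,Z_n)$. Let $\mathbb A$ be the one produced by the algorithm. Under $\mathbb B$, let the $X_i$ be independent draws from $P_\theta$, and let $Z_n\sim\N(\theta,I/n)$ be independent of them. In both cases, the earlier $Z_i$ are given by
\[
n_iZ_i=nZ_n+\sum_{l>i}\psi_l.
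\]
For fixed $X_1,\ldots,X_n$, the map from $Z_n$ to $Z_0$ has Jacobian $2^{-D}$. With $W_i=Z_i-\theta$, it follows that
\begin{align}
\log\frac{\dif\mathbb B}{\dif\mathbb A}=\frac D2\log2+n\|W_0\|_2^2-\frac n2\|W_n\|_2^2+\sum_{i=1}^n\log\frac{1+\theta^\T\psi_i}{1+g(Z_{i-1},X_i)}. \label{eq:llr}
\end{align}

From now on, expectations are under $\mathbb B$. By (\ref{eq:features}) and the conditions on $\theta$ and $n$,
\begin{gather*}
\E\psi_i=\theta,\qquad\E\|\psi_i\|_2^6\le2R^6,\qquad\|\E\psi_i\psi_i^\T-I\|_\op\le R^4/\sqrt n,\\
D':=\E\|\psi_i-\theta\|_2^2=D+O(R^4/\sqrt n).
\end{gather*}
The vector $n_iW_i$ is a sum of independent centered vectors, and is independent of $X_i$. Hence
\begin{align}
\E\|W_i\|_2^2=\frac{nD+(n-i)D'}{n_i^2}=\frac D{n_i}+O(R^4n^{-3/2}). \label{eq:W}
\end{align}
By the Marcinkiewicz--Zygmund inequality in Euclidean space, $\|W_i\|_2$ and $\|Z_i\|_2$ have $L_6$ norms $O(R/\sqrt n)$. By (\ref{eq:W}), the second and third terms of (\ref{eq:llr}) have total expectation $O(R^4/\sqrt n)$.

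\medskip
(Step 3) We bound the sum in (\ref{eq:llr}). Fix $i$, and put $y_0=\theta^\T\psi_i$ and $y=Z_{i-1}^\T\psi_i$. Then
\[
y=y_0+W_i^\T\psi_i+\frac{(\psi_i-\theta-W_i)^\T\psi_i}{n_{i-1}}.
\]
The three terms have $L_2$ norms $O(R^2/\sqrt n)$, $O(R^2/\sqrt n)$ and $O(R^2/n)$. Because $W_i$ is centered and independent of $\psi_i$, we have $\E(y-y_0)=D'/n_{i-1}$ and
\[
\E(y^2-y_0^2)=\E(W_i^\T\psi_i)^2+O(R^4n^{-3/2})=\frac D{n_i}+O(R^6n^{-3/2}).
\]
By the Cauchy--Schwarz inequality, $\E|y_0|^3$ and $\E\Delta^3$ are $O(R^6n^{-3/2})$, where $\Delta$ is evaluated at $(Z_{i-1},X_i)$. Combining (\ref{eq:log}) with $\log(1+y_0)\le y_0-y_0^2/2+y_0^3/3$ gives
\begin{align*}
\E\log\frac{1+\theta^\T\psi_i}{1+g(Z_{i-1},X_i)}
&\le-\frac{D'}{n_{i-1}}+\frac D{2n_i}+O(R^6n^{-3/2})\\
&=-\frac D{2n_{i-1}}+O(R^6n^{-3/2}).
\end{align*}
Since $\sum_{i=1}^n1/n_{i-1}=\log2+O(1/n)$, the sum over $i$ cancels the first term of (\ref{eq:llr}). The Kullback--Leibler divergence $\E\log(\dif\mathbb B/\dif\mathbb A)$ is thus $O(R^6/\sqrt n)$, and Pinsker's inequality completes the proof. \qed

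\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Bandeira, A.S., Kunisky, D. and Wein, A.S. (2020). Computational hardness of certifying bounds on constrained PCA problems. \emph{ITCS}. arXiv:1902.07324.
\item Brennan, M. and Bresler, G. (2020). Reducibility and statistical-computational gaps from secret leakage. \emph{COLT}.
\item Brennan, M., Bresler, G. and Huleihel, W. (2018). Reducibility and computational lower bounds for problems with planted sparse structure. \emph{COLT}.
\item Bresler, G. and Harbuzova, A. (2026). Average-case reductions for $k$-XOR and tensor PCA. arXiv:2601.19016.
\item Bruna, J., Regev, O., Song, M.J. and Tang, Y. (2021). Continuous LWE. \emph{STOC}.
\item Chen, M., Gao, C. and Ren, Z. (2018). Robust covariance and scatter matrix estimation under Huber's contamination model. \emph{Ann. Statist.} 46, 1932--1960.
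\item Cheng, Y., Diakonikolas, I., Ge, R. and Woodruff, D. (2019). Faster algorithms for high-dimensional robust covariance estimation. \emph{COLT}.
\item Davis, D., D\'iaz, M. and Wang, K. (2021). Clustering a mixture of Gaussians with unknown covariance. arXiv preprint.
\item Diakonikolas, I., Hopkins, S.B., Pensia, A. and Tiegel, S. (2024). SoS certificates for sparse singular values and their applications: robust statistics, subspace distortion, and more. arXiv:2412.21203.
\item Diakonikolas, I., Kane, D.M. and Pensia, A. (2020). Outlier robust mean estimation with subgaussian rates via stability. \emph{NeurIPS}.
\item Diakonikolas, I., Kane, D.M., Pensia, A. and Pittas, T. (2023). Near-optimal algorithms for Gaussians with Huber contamination: mean estimation and linear regression. \emph{NeurIPS}.
\item Diakonikolas, I., Kane, D.M. and Stewart, A. (2017). Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. \emph{FOCS}.
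\item Diakonikolas, I., Karmalkar, S., Pang, S. and Potechin, A. (2024). Sum-of-squares lower bounds for non-Gaussian component analysis. \emph{FOCS}.
\item Diakonikolas, I., Kong, W. and Stewart, A. (2019). Efficient algorithms and lower bounds for robust linear regression. \emph{SODA}.
\item Gao, C., Yao, Y. and Zhu, W. (2020). Generative adversarial nets for robust scatter estimation: a proper scoring rule perspective. \emph{J. Mach. Learn. Res.} 21.
\item Hardt, M. and Moitra, A. (2013). Algorithms and hardness for robust subspace recovery. \emph{COLT}.
\item Hopkins, S.B. and Li, J. (2019). How hard is robust mean estimation? \emph{COLT}.
\item Hopkins, S.B., Schramm, T., Shi, J. and Steurer, D. (2016). Fast spectral algorithms from sum-of-squares proofs: tensor decomposition and planted sparse vectors. \emph{STOC}.
\item Huber, P.J. (1964). Robust estimation of a location parameter. \emph{Ann. Math. Statist.} 35, 73--101.
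\item Jia, H. and Vijayaraghavan, A. (2026). Low-degree method fails to predict robust subspace recovery. arXiv:2603.02594.
\item Kunisky, D., Wein, A.S. and Bandeira, A.S. (2019). Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio. arXiv:1907.11636.
\item Lelarge, M. and Miolane, L. (2019). Fundamental limits of symmetric low-rank matrix estimation. \emph{Probab. Theory Related Fields} 173, 859--929.
\item Mao, C. and Wein, A.S. (2021). Optimal spectral recovery of a planted vector in a subspace. arXiv preprint.
\item Muirhead, R.J. (1982). \emph{Aspects of Multivariate Statistical Theory}. Wiley.
\item Nagda, A. and Wein, A.S. (2026). From weak to strong testing in Gaussian models. arXiv:2609.36050.
\item Richard, E. and Montanari, A. (2014). A statistical model for tensor PCA. \emph{NeurIPS}.
\item Sohn, Y. and Wein, A.S. (2025). Sharp phase transitions in estimation with low-degree polynomials. arXiv:2502.14407.
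\item Wang, Z. and Tan, Z. (2021). Tractable and near-optimal adversarial algorithms for robust estimation in contaminated Gaussian models. arXiv:2112.12919.
\item Zadik, I., Song, M.J., Wein, A.S. and Bruna, J. (2022). Lattice-based methods surpass sum-of-squares in clustering. \emph{COLT}.
\end{list}

\end{document}
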